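\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\X{\mathcal X}
\def\G{\mathcal G}
\def\I{\mathcal I}
\def\M{\mathcal M}
\def\DD{\mathcal D}
\def\ZZ{\mathcal Z}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\ep{\epsilon}
\def\w{\omega}
\def\bh{\mathbf h}
\def\bn{\mathbf n}
\def\be{\mathbf e}

\begin{document}

\title[Pointwise polynomial multiple convergence]{Pointwise polynomial multiple convergence for nilpotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $p_1,\dots,p_k\in\R[t]$ are pairwise independent and $(T_1^s),\dots,(T_k^s)$ are measure preserving flows whose time-one maps generate a nilpotent group, then for all bounded $f_1,\dots,f_k$ the limit
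\[
\lim_{R\to\infty}\frac1R\int_0^R f_1(T_1^{p_1(t)}x)\cdots f_k(T_k^{p_k(t)}x)\,dt
\]
exists almost everywhere. This is the continuous-time Furstenberg--Bergelson--Leibman conjecture for such iterates. No relation is needed between flows whose polynomials have different degrees. We also obtain almost everywhere convergence for nilpotent groups of transformations along sequences such as $n,\ n+[\sqrt n],\dots,\ n+[k\sqrt n]$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(X,\X,\mu)$ is a Lebesgue probability space. A \emph{transformation} is an invertible measure preserving map of $X$, and a \emph{flow} is a jointly measurable one-parameter group $(T^s)_{s\in\R}$ of transformations. We write $[s]$ and $\{s\}$ for the integer and fractional parts of $s$. Non-constant real polynomials $p_1,\dots,p_k$ are \emph{pairwise independent} if $p_i-cp_j$ is non-constant whenever $i\ne j$ and $c\in\R$.

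Walsh \cite{Walsh} proved that for integer polynomials $p_i$ the averages
\begin{equation}\label{discrete}
\frac1N\sum_{n=1}^N f_1(T_1^{p_1(n)}x)\cdots f_k(T_k^{p_k(n)}x)
\end{equation}
converge in $L^2(\mu)$ if $T_1,\dots,T_k$ generate a nilpotent group. Solvability is not enough \cite{BL02}. Frantzikinakis and Host \cite{FH} showed that for the iterates $n,p(n)$ with $\deg p\ge2$, zero entropy of $T_1$ can replace any algebraic assumption. Huang, Shao and Ye \cite{HSY} showed that it cannot do so for two polynomials of degree at least $5$, and counterexamples are now known for two non-linear polynomials \cite{KS} and for two linear ones \cite{Austin24,KS}.

Much less is known about almost everywhere convergence. The Furstenberg--Bergelson--Leibman conjecture \cite{BL02} predicts it for nilpotent groups. Frantzikinakis and Host expect it in their theorem too, and they reduced this to the case of \eqref{discrete} with one transformation and the iterates $p(n+1),\dots,p(n+k)$ \cite[Proposition 1.5]{FH}. For general systems the conjecture is known for one function \cite{Bou89} (also in groups of step two \cite{IMMS}), for two linear iterates of one transformation \cite{Bou90}, and for commuting transformations with polynomials of distinct degrees \cite{KMT,KMPWW}. The iterates $n,2n,\dots,kn$ of a mixing transformation are treated in the recent preprint \cite{OpenAI}.

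For flows one replaces the sum by an integral. Mean convergence is then understood \cite{Potts,Austin12,BLM}, and the pointwise problem for commuting flows is posed in \cite[Question 1.1]{HSX}. After the work of Christ, Durcik, Kova\v c and Roos \cite{CDKR} on the pair $t,t^2$, Frantzikinakis obtained the following, as a special case of \cite[Theorem 1.11]{Fr}.

\medskip
\noindent{\bf Theorem F.}
{\em Let $(T_1^s),\dots,(T_k^s)$ be arbitrary flows and $c_1,\dots,c_k$ distinct positive numbers. Then for $f_1,\dots,f_k\in L^\infty(\mu)$ the averages $\frac1R\int_0^R\prod_i f_i(T_i^{t^{c_i}}x)\,dt$ converge almost everywhere.}
\medskip

This rests on the different growth rates: the fastest factor averages out while the others are nearly constant. Huang, Shao and Xiao \cite{HSX} combined this mechanism with double recurrence, and Hsu and Lin \cite{HL} proved related bilinear smoothing inequalities for general plane curves. As far as we know, almost everywhere convergence was open for $t^2,\ t^2+t,\ t^2+2t$, even for a single flow.

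Our main result allows any number of polynomials of the same degree, and nilpotent groups of any step. We write $\ZZ_\infty(T)$ for the join of the Host--Kra factors of a transformation $T$.

\medskip
\noindent{\bf Main Theorem.}
{\em Let $p_1,\dots,p_k\in\R[t]$ be pairwise independent, and let $(T_1^s),\dots,(T_k^s)$ be flows on $(X,\X,\mu)$ with time-one maps $T_1,\dots,T_k$. Assume that
\begin{equation}\label{nil}
\text{for each $d$, the maps $T_i$ with $\deg p_i=d$ generate a nilpotent group.}
\end{equation}
Then for all $f_1,\dots,f_k\in L^\infty(\mu)$ the limit
\begin{equation}\label{main}
\lim_{R\to\infty}\frac1R\int_0^R f_1(T_1^{p_1(t)}x)\cdots f_k(T_k^{p_k(t)}x)\,dt
\end{equation}
exists for $\mu$-a.e.\ $x$. Moreover:
\begin{enumerate}
\item the limit is $0$ if $\E(f_j|\ZZ_\infty(T_j))=0$ for some $j$;
\item if $1,p_1,\dots,p_k$ are linearly independent over $\R$, the limit is $\prod_i\E(f_i|\I_i)$, where $\I_i$ is the $\sigma$-algebra of sets invariant under the $i$-th flow.
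\end{enumerate}}
\medskip

The proof also gives a theorem in discrete time, for iterates of at most linear growth.

\medskip
\noindent{\bf Corollary.}
{\em Let $p_1,\dots,p_k\in\R[t]$ be pairwise independent, let $m\ge\max_i\deg p_i$ be an integer, and let $T_1,\dots,T_k$ be transformations satisfying \eqref{nil}. Then for all $f_1,\dots,f_k\in L^\infty(\mu)$ the averages
\[
\frac1N\sum_{n=1}^N f_1\big(T_1^{[p_1(n^{1/m})]}x\big)\cdots f_k\big(T_k^{[p_k(n^{1/m})]}x\big)
\]
converge almost everywhere. The limit is $0$ if $\E(f_j|\ZZ_\infty(T_j))=0$ for some $j$.}
\medskip

\begin{rem}\
\begin{enumerate}
\item If $\deg p\ge2$, then $p(t+1),\dots,p(t+k)$ are pairwise independent. So the Main Theorem proves the continuous-time form of the hypothesis in \cite[Proposition 1.5]{FH}.

\item The Corollary applies to $\frac1N\sum_{n\le N}\prod_{j}f_j(T_j^{\,n+[jn^{1/m}]}x)$ for every $m\ge2$. Thus the diagonal averages of a nilpotent group converge almost everywhere after a perturbation by an arbitrarily small power of $n$. In both results, weak mixing of all the $T_j$ makes the limit equal to $\prod_j\int f_j\,d\mu$.

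\item For mean convergence of \eqref{discrete}, the analogue of part (1) was proved for commuting transformations in \cite{FK}, and for groups of step two and distinct degrees in \cite{KKS}. Part (2) is a continuous-time, pointwise form of \cite[Conjecture 1.7]{KKS}.

\item By \cite[Proposition 1.4]{FH}, the double averages along $n,\ n+[\sqrt n]$ and along $n,\ [n^{1+1/m}]$ can diverge for unrelated transformations. So neither \eqref{nil} nor the condition on $m$ can be removed from the Corollary.

\item We do not prove the conjecture of Frantzikinakis and Host, or any new case of \eqref{discrete} with integer polynomials. Our argument changes the time variable continuously, which is impossible on a sparse set of times. We also do not treat proportional polynomials, which would include the problem for linear iterates, or general polynomial words in several flows.
\end{enumerate}
\end{rem}

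Here is the idea of the proof. The main step, Proposition \ref{key}, bounds an average at scale $U$ by a Host--Kra type average of one function \emph{at the same point $x$}, outside a set of measure $U^{-c}$. The Borel--Cantelli lemma then takes the place of the usual oscillation inequalities.

Suppose that the bound fails on a set $E$ of measure $U^{-o(1)}$. The usual van der Corput inequality integrates over $x$ and loses sight of so small a set. Instead we choose an integer $D$ for which many pairs $x,T_i^Dx$ lie in $E$, and we apply the Cauchy--Schwarz inequality in the time variable only. This removes the $i$-th function. The measure of $E$ is raised to a fixed power, but the average stays bounded below by a constant. Moving $x$ to $T_i^Dx$ has to be compensated by a change of time. As the ratios $p_j'/p_i'$ are not constant, this change is slightly non-linear from the point of view of the other functions. After boundedly many steps only copies of one function are left, on conjugates of one transformation, and their time variables differ by small non-linear terms. We can therefore start again, and in a nilpotent group the conjugates eventually coincide. At that stage the non-linear terms give a power saving through an oscillatory maximal inequality.

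The elimination scheme is a form of the PET induction of Bergelson \cite{Ber}, as adapted to nilpotent groups by Leibman \cite{Lei98}. The choice of $D$ imitates the proof of Szemer\'edi's cube lemma. The maximal inequality is proved by the $TT^*$ method of Stein and Wainger \cite{SW}, and the localization that leads to it is in the spirit of \cite{CDR}. The passage from a pointwise seminorm bound to convergence follows the pattern of Chu and Frantzikinakis \cite{CF}.

\section{Proof of the main result}

We first collect the tools and restate the theorem in a form that covers flows and transformations together. Then we prove the pointwise seminorm bound and deduce the Main Theorem from it.

Functions on $X$ are real-valued. We write $\E_{u\in I}$ for the average over an interval or a finite set $I$, $e(s)=e^{2\pi is}$, $\Omega_H=\{-H,\dots,H\}$, and $A\ll B$ for $A=O(B)$. After discarding a null set, all relations in the countable group generated by $T_1,\dots,T_k$ hold everywhere.

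\subsection{Observables}
A \emph{$T$-observable} is a bounded measurable function $F:X\times\R\to\R$ with
\[
F(Tx,s)=F(x,s+1).
\]
Examples are $f(T^{[s]}x)$, and $f(T^sx)$ when $T$ is the time-one map of a flow. We call $F$ \emph{Lipschitz} if it is Lipschitz in $s$, uniformly in $x$. With $\I(T)$ the $\sigma$-algebra of $T$-invariant sets, put
\[
\M F=\E\Big(\int_0^1F(\cdot,s)\,ds\,\Big|\,\I(T)\Big).
\]
For a function $a$ of a real or integer variable let $\Delta_ha(s)=a(s)a(s+h)$, and for $\bh=(h_1,\dots,h_K)$ let $\Delta_\bh=\Delta_{h_1}\cdots\Delta_{h_K}$. This is the identity if $K=0$. On functions of $(x,s)$ these operators act in $s$. For $f:X\to\R$ and $h\in\Z$ we put $\Delta_hf=f\cdot f\circ T^h$.

A non-constant polynomial $p$ with positive leading coefficient has an inverse $p^{-1}$ near $+\infty$, given by a convergent Puiseux series.

\begin{lem}\label{change}
Let $p$ be such a polynomial and let $a:[0,\infty)\to\R$ be bounded and measurable. Suppose that $\E_{u\in[\lambda^j,\lambda^{j+1}]}\,a(p^{-1}(u))\to0$ as $j\to\infty$, for each rational $\lambda\in(1,2]$. Then $\E_{t\in[0,R]}\,a(t)\to0$.
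\end{lem}

\begin{proof}
Let $t_j=p^{-1}(\lambda^j)$. On $[\lambda^j,\lambda^{j+1}]$ the derivative of $p^{-1}$ varies by a factor of at most $\lambda+o(1)$. So the average of $a$ over $[t_j,t_{j+1}]$ is $O(\lambda-1)+o(1)$. Since $t_{j+1}/t_j\le\lambda+o(1)$, the same holds for the average over $[0,R]$. Let $\lambda\to1$.
\end{proof}

For such $p$, Birkhoff's theorem and Lemma \ref{change} show that for a.e.\ $x$ and all $\lambda>1$,
\begin{equation}\label{birkhoff}
\lim_{U\to\infty}\E_{u\in[U,\lambda U]}F(x,u)=\lim_{R\to\infty}\E_{t\in[0,R]}F(x,p(t))=\M F(x).
\end{equation}

\subsection{Host--Kra factors and nilsequences}
In this subsection $G$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice in $G$, and $\Phi:G/\Gamma\to\R$ is continuous. A \emph{nilsequence} is a uniform limit of sequences $\Phi(b^n\Gamma)$ with $b\in G$. The assumptions on $G$ cause no loss of generality \cite{Lei05}. We use the following two consequences of the theory of Host and Kra \cite{HK}. Ergodicity is not assumed.

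\begin{thm}\label{HK}
Let $T$ be a transformation and $f\in L^\infty(\mu)$.
\begin{enumerate}
\item \cite{HK,HKbook} If $\E(f|\ZZ_\infty(T))=0$, then for every $K\ge0$
\[
\lim_{H\to\infty}\E_{\bh\in\Omega_H^K}\big\|\E(\Delta_\bh f|\I(T))\big\|_{L^2(\mu)}^2=0.
\]
\item \cite[Proposition 3.1]{CFH} If $f$ is $\ZZ_\infty(T)$-measurable, then $f$ is an $L^1(\mu)$-limit of bounded functions $\tilde f$ for which $(\tilde f(T^nx))_{n\in\N}$ is a nilsequence for a.e.\ $x$.
\end{enumerate}
\end{thm}

A \emph{nilweight} is a function
\[
W(t)=\Phi\big(b_1^{P_1(t)}\cdots b_l^{P_l(t)}\Gamma\big),
\]
where $b_1,\dots,b_l\in G$ commute and $P_1,\dots,P_l\in\R[t]$. Products of nilweights are nilweights. The Gowers norm of $a:\{1,\dots,H\}\to\R$ is given by
\[
\|a\|_{r,H}^{2^r}=\E_{(n,\bh)}\Delta_\bh a(n).
\]
Here the average is over those $(n,\bh)\in\Z\times\Z^r$ for which $\Delta_\bh a(n)$ is defined. There are $\gg_rH^{r+1}$ of them.

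\begin{lem}\label{weights}
Let $W$ be a nilweight.
\begin{enumerate}
\item The mean value $\lim_{R\to\infty}\E_{t\in[0,R]}W(t)$ exists.
\item If $1,p_1,\dots,p_k$ are linearly independent and $W_i(t)=\Phi_i(b_i^{p_i(t)}\Gamma_i)$, then the mean value of $W_1\cdots W_k$ is the product of the mean values of the $W_i$.
\item Let $p$ be non-constant with positive leading coefficient. There is $r\in\N$, and for every $\ep>0$ there is $C_\ep$, with the following property. If $H$ is large and $u$ is large in terms of $H$, then every $a$ with $|a|\le1$ satisfies
\[
\big|\E_{1\le n\le H}\,W(p^{-1}(u+n))\,a(n)\big|\le\ep+C_\ep\|a\|_{r,H}^{2^r}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \cite{Lei05}, the averages of $\Phi(g(n)\Gamma)$ converge for every polynomial sequence $g$ in $G$. Apply this to $W(n+z)$ and integrate over $z\in[0,1]$.

(2) A horizontal character is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subset\Z$. By \cite{Lei05}, $g(n)\Gamma$ is equidistributed if $\eta(g(n))$ is equidistributed modulo $1$ for every $\eta\ne0$. If $\eta_i(b_i)=0$ for a non-zero horizontal character $\eta_i$ of $G_i$, we replace $G_i$ by $\ker\eta_i$, which has smaller dimension. So we may assume that this does not occur. Then $\sum_i\eta_i(b_i)p_i(t)$ is non-constant for each of the countably many $(\eta_1,\dots,\eta_k)\ne0$. Choose $\theta>0$ so that all these polynomials have irrational leading coefficient after the substitution $t=\theta n+z$. Then $(b_i^{p_i(\theta n+z)}\Gamma_i)_{i\le k}$ is equidistributed in $\prod_iG_i/\Gamma_i$ for every $z$. Integrate over $z\in[0,\theta]$.

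(3) Let $d_0=\max_j\deg P_j$. The derivative of order $d_0+1$ of $P_j\circ p^{-1}$ tends to $0$. So for fixed $H$ and $u\to\infty$ we have $P_j(p^{-1}(u+n))=Q_{j,u}(n)+o(1)$ for $1\le n\le H$, where $Q_{j,u}$ is a polynomial of degree at most $d_0$. Since the $b_j$ commute and $G/\Gamma$ is compact,
\[
W(p^{-1}(u+n))=\Phi(g_u(n)\Gamma)+o(1),\qquad g_u(n)=\prod_jb_j^{Q_{j,u}(n)}.
\]
All the $g_u$ are polynomial with respect to one rational filtration of $G$, of degree $r-1$ say. By uniform approximation we may take $\Phi$ to be Lipschitz. The converse of the inverse theorem for the Gowers norms \cite[Appendix G]{GTZ} says that $|\E_{n\le H}\Phi(g_u(n)\Gamma)a(n)|\ge\ep/2$ implies $\|a\|_{r,H}\ge\d$. Here $\d>0$ depends only on $\ep$, $\Phi$ and the filtered nilmanifold. The assertion follows.
\end{proof}

\subsection{An oscillatory maximal inequality}

\begin{lem}\label{SW}
Let $\phi\in C^3[1,2]$ satisfy $\|\phi\|_{C^3}\le M$, $|\phi'|\ge1/M$ and $|(\phi''/\phi')'|\ge1/M$. Then for every interval $J\subset[1,2]$, every $\Lambda_0\ge1$ and every $\nu\in L^2(\R)$,
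\[
\Big\|\sup_{|\Lambda|\ge\Lambda_0}\Big|\int_J\nu(y-v)\,e(\Lambda\phi(v))\,dv\Big|\Big\|_{L^2(dy)}\ll_M\Lambda_0^{-1/6}\|\nu\|_2 .
\]
\end{lem}

\begin{proof}
It suffices to bound the linear operator $\mathcal T$ obtained by letting $\Lambda=\Lambda(y)$ be a measurable function with $|\Lambda(y)|\ge\Lambda_0$. The kernel of $\mathcal T\mathcal T^*$ is
\[
\mathcal K(y,y')=\int_{(y-J)\cap(y'-J)}e(\Theta(z))\,dz,\qquad
\Theta(z)=\Lambda(y)\phi(y-z)-\Lambda(y')\phi(y'-z).
\]
It vanishes unless $\d=|y-y'|\le1$. Let $\Lambda_*=\max(|\Lambda(y)|,|\Lambda(y')|)$. The linear map $(\Lambda(y),\Lambda(y'))\mapsto(\Theta'(z),\Theta''(z))$ has bounded entries, and its determinant has absolute value
\[
|\phi'(y-z)\phi'(y'-z)|\,\Big|\frac{\phi''}{\phi'}(y-z)-\frac{\phi''}{\phi'}(y'-z)\Big|\gg\d .
\]
So $|\Theta'|+|\Theta''|\gg\d\Lambda_*$ everywhere, while $|\Theta''|+|\Theta'''|\ll\Lambda_*$. We can therefore cut the range of integration into $O(1/\d)$ intervals of length at most $\d$, on each of which either $|\Theta'|\gg\d\Lambda_*$ throughout or $|\Theta''|\gg\d\Lambda_*$ throughout. An interval of the first kind contributes $O((\d\Lambda_*)^{-1})$, by integration by parts. One of the second kind contributes $O((\d\Lambda_*)^{-1/2})$, by van der Corput's second derivative test. Together with the trivial bound this gives
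\[
|\mathcal K(y,y')|\ll\min\big(1,\d^{-3/2}\Lambda_0^{-1/2}\big).
\]
The integral of the right side over $\d\in[0,1]$ is $O(\Lambda_0^{-1/3})$. Schur's test finishes the proof.
\end{proof}

\subsection{A reformulation, and an assumption on $p_1,\dots,p_k$}
We will prove the following statement, which contains a Wiener--Wintner version of the Main Theorem.

\begin{thm}\label{general}
Let $p_1,\dots,p_k\in\R[t]$ be pairwise independent, let $T_1,\dots,T_k$ be transformations satisfying \eqref{nil}, and let $F_i$ be a $T_i$-observable. There is a set of full measure on which
\[
\lim_{R\to\infty}\E_{t\in[0,R]}\,W(t)\prod_{i=1}^kF_i(x,p_i(t))
\]
exists for every nilweight $W$, and on which the following hold.
\begin{enumerate}
\item The limit is $0$ if for some $j$ we have $\E(F_j(\cdot,s)|\ZZ_\infty(T_j))=0$ for all $s$.
\item The limit is $\prod_i\M F_i(x)$ if $W=1$ and $1,p_1,\dots,p_k$ are linearly independent.
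\end{enumerate}
\end{thm}

Replacing $T_i$, $F_i(x,s)$, $p_i$ by $T_i^{-1}$, $F_i(x,-s)$, $-p_i$ changes neither the hypotheses nor the conclusions. So from now on all the $p_i$ have positive leading coefficients.

\subsection{Differencing on a small set}\label{sec-diff}

\subsubsection{}
In this subsection and the next, $\lambda\in(1,2]$ is fixed, $U$ runs through a sequence tending to infinity, and $I=[U,\lambda U]$. Sets, functions and transformations may depend on $U$. Exponents, the number of factors in a product, and everything called fixed do not. Asymptotic notation refers to $U\to\infty$ and is uniform in $x$ and $u$. We pass to subsequences freely.

An observable is \emph{regular} if it is bounded by $1$ and Lipschitz with a fixed constant. For fixed $\ep\in(0,1]$, a function $\Psi(x,u)$ is \emph{$\ep$-large on $E\subset X$} if
\[
\mu(E)=U^{-o(1)}\qquad\text{and}\qquad|\E_{u\in I}\Psi(x,u)|\ge\ep\quad\text{for all }x\in E.
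\]

A \emph{perturbation of order $\a\in(0,1)$} is a function on $[U/2,3U]$ of the form
\[
\varphi(u)=\sigma\phi(u/U),\qquad|\sigma|=U^{\a+o(1)}.
\]
Here $\sigma$ is a real number and $\phi(v)\to v^\gamma$ in $C^\infty[1/2,3]$, for some fixed $\gamma<1$ with $\gamma\ne0$. Thus $|\varphi^{(j)}|\le U^{\a-j+o(1)}$ for each $j$. We need two closure properties.

\begin{itemize}
\item[(P1)] A finite sum of perturbations of distinct orders is a perturbation, of the largest of these orders.
\item[(P2)] Let $q(u)=cu+\varphi(u)$, where $c>0$ is fixed and $\varphi$ has order $\a$. Let $D=U^{1-\a+\b+o(1)}$ with $\b\in(0,1)$. Then $D(1/c-1/q')$ is a perturbation of order $\b$.
\end{itemize}
The first is immediate. For the second, put $v=u/U$ and write
\[
D\Big(\frac1c-\frac1{q'(u)}\Big)=\frac{D\sigma\gamma}{c^2U}\cdot\frac{\phi'(v)/\gamma}{1+\sigma\phi'(v)/(cU)} .
\]
The last fraction tends to $v^{\gamma-1}$ in $C^\infty$, and $\gamma-1<0$.

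An \emph{admissible product} for the transformations $T_0,\dots,T_k$ is a function
\begin{equation}\label{admissible}
\Psi(x,u)=\prod_{i=0}^kF_i(x,q_i(u)),
\end{equation}
where $F_i$ is a regular $T_i$-observable, $q_0(u)=u$, and for $i\ge1$ the function $q_i(u)-c_iu$ is a perturbation of some order $\a_i$, with $c_i>0$ fixed.

\subsubsection{}
Fix an admissible product with $k\ge1$, and let $\G=\langle T_0,\dots,T_k\rangle$. Put
\[
\a=\min_{1\le i\le k}\a_i,\qquad\b=\a/4,\qquad r_i=1/q_i' .
\]
Then $r_i=O(1)$ and $|r_i'|+|q_i''|\le U^{\a_i-2+o(1)}$ for $i\ge1$. Let $\be_1,\dots,\be_k$ be the standard basis of $\Z^k$. Call $\bn\in\Z^k$ \emph{short} if $|n_i|\le U^{1-\a_i+\b+o(1)}$ for all $i$. A sum of boundedly many short vectors is short. For short $\bn$ define the change of time
\[
\kappa_\bn(u)=u-\sum_{i=1}^kn_ir_i(u).
\]

\begin{lem}\label{time}
Let $\bn$, $\bn'$ and $m\be_i$ be short. For $u\in[3U/4,5U/2]$,
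\begin{enumerate}
\item $|\kappa_\bn(u)-u|\le U^{1-\a+\b+o(1)}=o(U)$ and $\kappa_\bn'(u)=1+o(1)$;
\item $\kappa_\bn(\kappa_{\bn'}(u))=\kappa_{\bn+\bn'}(u)+o(1)$;
\item $q_i(\kappa_{\bn+m\be_i}(u))+m=q_i(\kappa_\bn(u))+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|n_ir_i|\le U^{1-\a+\b+o(1)}$ and $|n_ir_i'|\le U^{\b-1+o(1)}$, which gives (1). The error in (2) equals $\sum_in_i\big(r_i(u)-r_i(\kappa_{\bn'}(u))\big)$. So it is at most
\[
U^{\b-1+o(1)}\,U^{1-\a+\b+o(1)}=U^{-\a/2+o(1)}.
\]
By the mean value theorem, the error in (3) equals $m\,r_i(u)\big(q_i'(u)-q_i'(\xi)\big)$ for some $\xi$ with $|\xi-u|\le U^{1-\a+\b+o(1)}$. Since $|mq_i''|\le U^{\b-1+o(1)}$, it obeys the same bound.
\end{proof}

A \emph{term} is a triple $(j,w,\bn)$ with $0\le j\le k$, $w\in\G$ and $\bn$ short. It stands for the function
\[
(x,u)\mapsto F_j\big(wx,\ q_j(\kappa_\bn(u))\big).
\]
If $j\ge1$, its \emph{direction} is the element $(w^{-1}T_jw,\be_j)$ of the group $\G\times\Z^k$.

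Fix a direction $(S,\be_i)$. Let $\Pi$ be a product of boundedly many terms and let $m\be_i$ be short. We write $\Pi^{[m]}$ for the product obtained by replacing each term $(j,w,\bn)$ of $\Pi$ by $(j,wS^m,\bn+m\be_i)$. By Lemma \ref{time}(2) and regularity,
\[
\Pi(S^mx,\kappa_{m\be_i}(u))=\Pi^{[m]}(x,u)+o(1).
\]
By Lemma \ref{time}(1), the substitution $u\mapsto\kappa_{m\be_i}(u)$ changes the average of a bounded function over $I$ by $o(1)$. Hence
\begin{equation}\label{move}
\E_{u\in I}\Pi(S^mx,u)=\E_{u\in I}\Pi^{[m]}(x,u)+o(1).
\end{equation}
If the term $(i,w,\bn)$ has direction $(S,\be_i)$, then $wS^m=T_i^mw$, and so $F_i(wS^mx,s)=F_i(wx,s+m)$. Lemma \ref{time}(3) now gives
\begin{equation}\label{invariant}
P^{[m]}=P+o(1)\qquad\text{if all terms of $P$ have direction $(S,\be_i)$.}
\end{equation}

The next lemma is our substitute for the van der Corput inequality. What matters is that the lower bound $\ep^2/2$ does not depend on $\mu(E)$.

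\begin{lem}\label{vdC}
Let $P$ and $Q$ be products of boundedly many terms, and let all terms of $P$ have direction $(S,\be_i)$. Suppose that $PQ$ is $\ep$-large on $E$, and fix $\b'\in(0,\b]$. Then there is an integer $D=U^{1-\a_i+\b'+o(1)}$ such that $Q\,Q^{[D]}$ is $\ep^2/2$-large on a subset of $E$.
\end{lem}

\begin{proof}
Let $\d=\mu(E)$, $M=\lceil4/\ep^2\rceil$ and $N=[U^{1-\a_i+\b'}]$. Choose $m_1,\dots,m_M$ independently and uniformly from $\{1,\dots,N\}$, and let $E_1=\bigcap_aS^{-m_a}E$. The expected measure of $E_1$ is
\[
\int\big(\E_{1\le m\le N}1_E(S^mx)\big)^M\,d\mu(x)\ge\d^M .
\]
The probability that two of the $m_a$ are within $\d^MN/(4M^2)$ of each other is at most $\d^M/4+M^2/N$. This is at most $\d^M/2$ for large $U$, because $\d=U^{-o(1)}$. So we can fix $m_1<\dots<m_M$ such that $\mu(E_1)\ge\d^M/2$ and $m_b-m_a=NU^{-o(1)}$ for all $a<b$.

Let $x\in E_1$. Each $S^{m_a}x$ lies in $E$. By \eqref{move} and \eqref{invariant} there are signs $z_a=\pm1$ with
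\[
z_a\,\E_{u\in I}P(x,u)\,Q^{[m_a]}(x,u)\ge\ep-o(1)\qquad(1\le a\le M).
\]
Average over $a$ and apply the Cauchy--Schwarz inequality in $u$. Since $|P|\le1$,
\[
\ep^2-o(1)\le\E_{u\in I}\big(\E_a\,z_aQ^{[m_a]}(x,u)\big)^2
\le\frac1M+\max_{a<b}\big|\E_{u\in I}\big(Q^{[m_a]}Q^{[m_b]}\big)(x,u)\big| .
\]
So there are a pair $a<b$ and a set $E_2\subset E_1$ with $\mu(E_2)\ge\mu(E_1)/M^2$, such that
\[
\big|\E_{u\in I}\big(Q^{[m_a]}Q^{[m_b]}\big)(x,u)\big|\ge\tfrac34\ep^2-o(1)\qquad(x\in E_2).
\]
Put $D=m_b-m_a$. Then $Q^{[m_a]}Q^{[m_b]}=(Q\,Q^{[D]})^{[m_a]}$. By \eqref{move}, $Q\,Q^{[D]}$ is $\ep^2/2$-large on $S^{m_a}E_2\subset E$.
\end{proof}

\subsubsection{}
We now show that repeated use of Lemma \ref{vdC} removes all directions. Let $\DD$ be a finite subset of a group. In a \emph{move} we choose a \emph{pivot} $g\in\DD$, we are then given an integer $D$, and $\DD$ is replaced by
\[
(\DD\setminus\{g\})\ \cup\ g^{-D}(\DD\setminus\{g\})g^{D}.
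\]

\begin{lem}\label{game}
For $\ell,k\in\N$ there is $L(\ell,k)$ with the following property. In a nilpotent group of step at most $\ell$, every set with at most $k$ elements can be emptied in at most $L(\ell,k)$ moves, whatever integers $D$ are given.
\end{lem}

\begin{proof}
Let $\mathcal N_1\supset\dots\supset\mathcal N_{\ell+1}=\{1\}$ be the lower central series, with $\mathcal N_1$ the whole group. We prove the following by downward induction on $j$: if $C$ is a coset of $\mathcal N_j$, then $\DD\cap C$ can be emptied using only pivots in $C$, in a number of moves bounded in terms of $\ell$ and $|\DD\cap C|$. The case $j=1$ is the lemma. For $j=\ell+1$ one move suffices.

Let $j\le\ell$ and $g\in C$. If $z\in\mathcal N_j$, then $g^{-D}(gz)g^D\in gz\,\mathcal N_{j+1}$. So conjugation by $g^D$ maps each coset $C'\subset C$ of $\mathcal N_{j+1}$ onto itself. A move with pivot in $C$ therefore at most doubles $|\DD\cap C'|$, and in particular leaves an empty $\DD\cap C'$ empty. At the start at most $|\DD\cap C|$ of the cosets $C'$ meet $\DD$. Empty them one after another by the induction hypothesis.
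\end{proof}

A \emph{cube of dimension $K\ge0$} is a function
\begin{equation}\label{cube}
\Pi(x,u)=\prod_{\w\in\{0,1\}^K}F_\w\big(x,\ u+\w_1\varphi_1(u)+\dots+\w_K\varphi_K(u)\big).
\end{equation}
Here $F_\w$ is a regular observable for some transformation $T_\w$, and $\varphi_a$ is a perturbation of order $\b_a$, where $\b_1\le1/4$ and $\b_{a+1}=\b_a/100$. We call $F_{(0,\dots,0)}$ the \emph{base} of the cube. By (P1), a cube is an admissible product with its base in the role of $F_0$.

\begin{lem}\label{round}
Suppose that the admissible product \eqref{admissible} is $\ep$-large on $E$, and that $\G=\langle T_0,\dots,T_k\rangle$ is nilpotent of step at most $\ell$. Then some cube with base $F_0$ is $\ep'$-large on a subset of $E$. Its transformations are $T_\w=w_\w^{-1}T_0w_\w$, where $w_\w\in\G$ and $w_{(0,\dots,0)}=\mathrm{id}$. Its dimension is bounded in terms of $k$ and $\ell$, and $\ep'>0$ depends only on $\ep$, $k$ and $\ell$.
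\end{lem}

\begin{proof}
If $k=0$, then $\Psi$ is a cube of dimension $0$. Let $k\ge1$, and view $\Psi$ as the product of the terms $(j,\mathrm{id},0)$. At each stage let $\DD\subset\G\times\Z^k$ be the set of directions in the current product.

At step $a=1,2,\dots$ choose a pivot $(S_a,\be_{i_a})\in\DD$ according to Lemma \ref{game}. After passing to a subsequence, either $\DD$ is empty for all $U$ and we stop, or $i_a$ does not depend on $U$. Write the current product as $PQ$, where $P$ consists of all terms with the chosen direction. Apply Lemma \ref{vdC} with $\b'=\b_a:=100^{-a}\b$. It gives an integer $D_a$, and we continue with $Q\,Q^{[D_a]}$. The effect on $\DD$ is exactly a move. So after $K\le L(\ell,k)$ steps no term with $j\ge1$ is left. The product obtained is $2(\ep/2)^{2^K}$-large on a subset of $E$.

Terms with $j=0$ are never removed, and each step doubles them. At the end they are
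\[
\Big(0,\ w_\w,\ \sum_a\w_aD_a\be_{i_a}\Big),\qquad w_\w=S_1^{\w_1D_1}\cdots S_K^{\w_KD_K},\qquad\w\in\{0,1\}^K .
\]
Their product has the form \eqref{cube} with
\[
\varphi_a=D_a\Big(\frac1{c_{i_a}}-r_{i_a}\Big),\qquad
F_\w(x,s)=F_0\Big(w_\w x,\ s-\sum_a\frac{\w_aD_a}{c_{i_a}}\Big).
\]
By (P2), $\varphi_a$ is a perturbation of order $\b_a$. Finally, $F_\w$ is a regular observable for $w_\w^{-1}T_0w_\w$.
\end{proof}

\begin{prop}\label{single}
In Lemma \ref{round} one can arrange that $T_\w=T_0$ for all $\w$, with bounds of the same kind for the dimension and for $\ep'$.
\end{prop}

\begin{proof}
A cube is an admissible product, so we can apply Lemma \ref{round} $\ell$ times in succession. The base $F_0$ and its transformation $T_0$ never change. Let $\G=\G_1\supset\G_2\supset\cdots$ be the lower central series of the original group. We claim that after $j$ applications all transformations lie in $T_0\G_{j+1}$. This is trivial for $j=0$. If it holds for $j$, the elements $w_\w$ in the next application have the form $T_0^nz$ with $z\in\G_{j+1}$. Then $w_\w^{-1}T_0w_\w=z^{-1}T_0z\in T_0\G_{j+2}$, which proves the claim. Now use $\G_{\ell+1}=\{\mathrm{id}\}$.
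\end{proof}

\subsection{Cubes over one transformation}\label{sec-cube}

\begin{lem}\label{smooth}
Let $\varphi$ be a perturbation of order $\b\le1/4$, and let $h\in\Z$ be fixed. Let $A$ and $B$ be regular observables for the same transformation $T$, and let $J\subset[U,2U]$ be an interval. Then
\[
\Big\|\frac1U\int_J\big(A(x,u+h)-A(x,u)\big)\,B(x,u+\varphi(u))\,du\Big\|_{L^1(\mu)}\le U^{-\b/12+o(1)} .
\]
The bound is uniform in $J$, and in $A$ and $B$ with a given Lipschitz constant.
\end{lem}

\begin{proof}
Write $\varphi(u)=\sigma\phi(u/U)$, so that $\varphi'=O(|\sigma|/U)$. Put $B_h(x,s)=B(x,s-h)-B(x,s)$ and
\[
Z(x,v)=\frac1U\int_JA(x,v+u)\,B_h(x,v+u+\varphi(u))\,du .
\]
Translating $u$ by $h$ shows that the function to be estimated is $Z(x,0)+O(|\sigma|/U)$. Let $L=U^{1/2}$. Translating $u$ by $l$ shows that
\[
|Z(x,v+l)-Z(x,v)|\ll L|\sigma|/U\le U^{-1/4+o(1)}\qquad(0\le l\le L).
\]
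Moreover $Z(x,n)=Z(T^nx,0)$ for $n\in\Z$. Therefore
\[
\|Z(\cdot,0)\|_{L^1(\mu)}\le\int\E_{v\in[0,U]}\big|\E_{l\in[0,L]}Z(x,v+l)\big|\,d\mu(x)+U^{-1/4+o(1)} .
\]
We bound the integrand for each $x$. Let $\nu(v)$ be the sign of the inner average for $v\in[0,U]$, and let $\nu=0$ elsewhere. With $y=v+u$, the integrand equals
\begin{equation}\label{dual}
\frac1{U^2}\int_U^{3U}\!\!\int_J\nu(y-u)\,C_y(\varphi(u))\,du\,dy,
\end{equation}
where $C_y(z)=\E_{l\in[0,L]}A(x,y+l)B_h(x,y+l+z)$.

Let $a_y(l)=A(x,y+l)1_{[0,L]}(l)$ and $b_y(l)=B(x,y+l)1_{[-L,2L]}(l)$. For $|z|+|h|\le L$, Plancherel's theorem gives
\[
C_y(z)=\int_\R\rho_y(\xi)\,\big(e(-\xi h)-1\big)\,e(\xi z)\,d\xi,\qquad
\rho_y(\xi)=\frac1L\,\widehat{a_y}(-\xi)\,\widehat{b_y}(\xi),
\]
and $\|\rho_y\|_{L^1}\le\sqrt3$. For large $U$ this applies to $z=\varphi(u)$, and we insert it into \eqref{dual}. The frequencies $|\xi|\le|\sigma|^{-1/2}$ contribute $O(|\sigma|^{-1/2})$, because of the factor $e(-\xi h)-1$. After rescaling $y$ and $u$ by $U$, the other frequencies contribute
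\[
\ll\int_1^3\ \sup_{|\Lambda|\ge|\sigma|^{1/2}}\Big|\int_{J/U}\nu\big(U(y-v)\big)\,e(\Lambda\phi(v))\,dv\Big|\,dy .
\]
We have $\phi'\to\gamma v^{\gamma-1}$ and $(\phi''/\phi')'\to(1-\gamma)v^{-2}$, with $\gamma\ne0,1$. So Lemma \ref{SW} applies with a fixed $M$, and the last integral is $O(|\sigma|^{-1/12})$.
\end{proof}

\begin{prop}\label{cubebound}
Let $\Pi$ be a cube of dimension $K$ with base $F_0$, all of whose transformations are equal. Fix $H\in\N$. There is a fixed $c>0$ such that, for $x$ outside a set of measure $O(U^{-c})$,
\[
\big|\E_{u\in I}\Pi(x,u)\big|^{2^K}\le2^K\,\E_{\bh\in\Omega_H^K}\big|\E_{u\in I}\Delta_\bh F_0(x,u)\big|+o(1).
\]
\end{prop}

\begin{proof}
Let $\E^*_h$ denote the average over $h=h'-h''$, with $h',h''$ independent and uniform in $\{0,\dots,H\}$. On non-negative functions $\E^*_h\le2\,\E_{h\in\Omega_H}$. So it suffices to prove the inequality with $\E^*_{h_1}\cdots\E^*_{h_K}$ in place of $2^K\E_{\bh\in\Omega_H^K}$. We use induction on $K$, the case $K=0$ being trivial.

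Write $\Pi=\Pi_0\Pi_1$, according to the value of $\w_1$ in \eqref{cube}. Cut $I$ into $\lceil U^{\b_1/50}\rceil$ equal intervals $J$. On the $H$-neighbourhood of each $J$, the functions $\varphi_2,\dots,\varphi_K$ are constant up to an error $U^{-\b_1/100+o(1)}$. Replacing them by constants gives regular observables $A_J$ and $B_J$ such that, on this neighbourhood and up to such an error,
\[
\Pi_0(x,u)=A_J(x,u),\qquad\Pi_1(x,u)=B_J(x,u+\varphi_1(u)).
\]
Apply Lemma \ref{smooth} on each $J$ and sum. For $0\le h\le H$ we get
\[
\big\|\E_{u\in I}\big(\Pi_0(x,u+h)-\Pi_0(x,u)\big)\Pi_1(x,u)\big\|_{L^1(\mu)}
\le U^{\frac{\b_1}{50}-\frac{\b_1}{12}+o(1)}+U^{-\frac{\b_1}{100}+o(1)} .
\]
By Markov's inequality, outside a set of measure $O(U^{-\b_1/200})$,
\[
\E_{u\in I}\Pi(x,u)=\E_{u\in I}\big(\E_{0\le h\le H}\Pi_0(x,u+h)\big)\Pi_1(x,u)+o(1).
\]
For these $x$ apply the Cauchy--Schwarz inequality, and use $\varphi_a(u+h)=\varphi_a(u)+o(1)$. This gives
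\[
\big|\E_{u\in I}\Pi(x,u)\big|^2\le\E^*_h\,\E_{u\in I}\prod_{\w:\,\w_1=0}(\Delta_hF_\w)\Big(x,\ u+\sum_{a\ge2}\w_a\varphi_a(u)\Big)+o(1).
\]
For each of the finitely many $h$, the product on the right is a cube of dimension $K-1$ with base $\Delta_hF_0$. Raise both sides to the power $2^{K-1}$, and use Jensen's inequality and the induction hypothesis.
\end{proof}

\subsection{A pointwise seminorm estimate}
In this subsection the following data do not depend on $U$. The transformations $T_0,\dots,T_k$, where $k\ge0$, generate a nilpotent group of step at most $\ell$. Each $F_i$ is a Lipschitz $T_i$-observable bounded by $1$. The polynomials $p_0,\dots,p_k$ are pairwise independent, of the same degree $d$, with positive leading coefficients. For large $u$ put
\[
q_i(u)=p_i(p_0^{-1}(u)),\qquad\Psi(x,u)=\prod_{i=0}^kF_i(x,q_i(u)).
\]
Let $c_0=1$. For $i\ge1$ we have $p_i=c_ip_0+\tilde p_i$ with $c_i>0$ and $1\le\deg\tilde p_i<d$. This is where pairwise independence is used. The function $q_i(u)-c_iu=\tilde p_i(p_0^{-1}(u))$ is a convergent Puiseux series at infinity with leading exponent $\a_i=\deg\tilde p_i/d\in(0,1)$. It is thus a perturbation of order $\a_i$, and $\Psi$ is admissible along every sequence $U\to\infty$.

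\begin{prop}\label{key}
There is $K_0=K_0(k,\ell)$, and for every $\ep\in(0,1]$ there is $\tau=\tau(\ep,k,\ell)>0$, with the following property. For all $H\in\N$ and $\lambda\in(1,2]$ there is $c>0$ such that, for all large $U$, the inequality
\begin{equation}\label{keyineq}
\big|\E_{u\in[U,\lambda U]}\Psi(x,u)\big|\le\ep+\frac1\tau\sum_{K=0}^{K_0}\E_{\bh\in\Omega_H^K}\big|\E_{u\in[U,\lambda U]}\Delta_\bh F_0(x,u)\big|
\end{equation}
holds outside a set of measure at most $U^{-c}$.
\end{prop}

\begin{proof}
Let $K_0$ be the bound for the dimension in Proposition \ref{single}, let $\ep'\le1$ be as there, and put $\tau=2^{-K_0-1}(\ep')^{2^{K_0}}$. Let $E_U$ be the set where \eqref{keyineq} fails. On $E_U$ the left side exceeds $\ep$. Since the left side is at most $1$, the sum over $K$ is less than $\tau$ on $E_U$.

If no $c$ has the stated property, then $\mu(E_U)=U^{-o(1)}$ along some sequence $U\to\infty$. So $\Psi$ is $\ep$-large on $E_U$. By Proposition \ref{single}, a cube of dimension $K\le K_0$ with base $F_0$, and with all transformations equal to $T_0$, is $\ep'$-large on some $E'\subset E_U$. As $\mu(E')=U^{-o(1)}$, for large $U$ there is a point of $E'$ outside the exceptional set of Proposition \ref{cubebound}. At this point $(\ep')^{2^K}\le2^K\tau+o(1)$, contrary to the choice of $\tau$.
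\end{proof}

Call a $T$-observable \emph{elementary} if it has the form
\begin{equation}\label{elementary}
F(x,s)=f(T^{[s]}x)\,\chi(\{s\}),
\end{equation}
where $|f|,|\chi|\le1$ and $\chi$ is a Lipschitz function on $[0,1]$ vanishing at both endpoints. Such an $F$ is Lipschitz. We call it \emph{uniform} if $\E(f|\ZZ_\infty(T))=0$.

\begin{prop}\label{vanish}
Suppose that $F_0$ is elementary and uniform. Then for a.e.\ $x$,
\[
\lim_{R\to\infty}\E_{t\in[0,R]}\,V(t)\,W(t)\prod_{i=0}^kF_i(x,p_i(t))=0
\]
for every nilweight $W$ and every finite product $V$ of functions $\psi(P(t))$, where $\psi$ is Lipschitz, $|\psi|\le1$, and $P$ is a polynomial of degree less than $d$.
\end{prop}

\begin{proof}
Fix a rational $\lambda\in(1,2]$, let $U$ run through the powers of $\lambda$, and write $I=[U,\lambda U]$. For fixed $h$ we have $q_i(u+h)=q_i(u)+c_ih+o(1)$. So for fixed $\bh\in\Z^r$,
\[
\Delta_\bh\Psi(x,u)=\prod_{i=0}^k(\Delta_{c_i\bh}F_i)(x,q_i(u))+o(1).
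\]
Apply Proposition \ref{key} to the observables $\Delta_{c_i\bh}F_i$. The measures of the exceptional sets are summable over $U$. By the Borel--Cantelli lemma and \eqref{birkhoff}, for a.e.\ $x$, all $r$, $H$, $\bh$ and all rational $\ep\in(0,1]$,
\[
\limsup_U\big|\E_{u\in I}\Delta_\bh\Psi(x,u)\big|\le\ep+\frac1\tau\sum_{K=0}^{K_0}\E_{\bh'\in\Omega_H^K}\big|\M(\Delta_{\bh'}\Delta_\bh F_0)(x)\big| .
\]
Recall that $\tau$ does not depend on $\bh$ or $H$. Averaging over $\bh\in\Omega_H^r$ gives
\[
\limsup_U\E_{u\in I}\|\Psi(x,u+\cdot)\|_{r,H}^{2^r}\ll_r\ep+\frac{N_{r,H}(x)}\tau,\qquad
N_{r,H}=\sum_{K=r}^{r+K_0}\E_{\bh\in\Omega_H^K}|\M(\Delta_\bh F_0)| .
\]
With $f$ as in \eqref{elementary} we have $|\M(\Delta_\bh F_0)|\le|\E(\Delta_\bh f|\I(T_0))|$. By Theorem \ref{HK}(1), $N_{r,H}\to0$ in $L^1(\mu)$ as $H\to\infty$. By Fatou's lemma, $\liminf_HN_{r,H}(x)=0$ for a.e.\ $x$. So for a.e.\ $x$, all $r$ and all rational $\lambda\in(1,2]$,
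\begin{equation}\label{localuniform}
\liminf_{H\to\infty}\ \limsup_U\ \E_{u\in I}\|\Psi(x,u+\cdot)\|_{r,H}^{2^r}=0 .
\end{equation}

Fix such an $x$, and let $V$ and $W$ be given. If $\deg P<d$, the derivative of $P\circ p_0^{-1}$ tends to $0$. So $V(p_0^{-1}(u+n))=V(p_0^{-1}(u))+o(1)$ for fixed $n$. Hence for $\ep>0$ and large fixed $H$, Lemma \ref{weights}(3) gives
\begin{align*}
\big|\E_{u\in I}(VW)(p_0^{-1}(u))\,\Psi(x,u)\big|
&\le\E_{u\in I}\big|\E_{1\le n\le H}W(p_0^{-1}(u+n))\,\Psi(x,u+n)\big|+o(1)\\
&\le\ep+C_\ep\,\E_{u\in I}\|\Psi(x,u+\cdot)\|_{r,H}^{2^r}+o(1).
\end{align*}
By \eqref{localuniform} the left side tends to $0$. Lemma \ref{change} completes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\subsubsection{Proof of Theorem \ref{general}}
Suppose that one observable $F_j$ is replaced by $F_j'$. By \eqref{birkhoff}, for a.e.\ $x$ and every $W$, the upper limit of the resulting change in the averages is at most
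\[
\sup|W|\cdot\prod_{i\ne j}\sup|F_i|\cdot\M(|F_j-F_j'|)(x).
\]
The integral of $\M(|F_j-F_j'|)$ is the distance between $F_j$ and $F_j'$ in $L^1(X\times[0,1))$. So in each $F_j$ separately, the conclusions of the theorem pass to linear combinations and to $L^1$-limits.

Call the elementary observable \eqref{elementary} \emph{structured} if $(f(T^nx))_{n\in\N}$ is a nilsequence for a.e.\ $x$. By Theorem \ref{HK}(2), the uniform and the structured observables together span a dense subspace of $L^1(X\times[0,1))$. An observable satisfying the hypothesis of (1) lies in the closed span of the uniform ones. We may therefore assume that each $F_i$ is elementary and either uniform or structured, and in (1) that $F_j$ is uniform.

For $\chi$ as in \eqref{elementary} we have
\[
\Phi(b^{[s]}\Gamma)\,\chi(\{s\})=\widetilde\Phi(b^s\Gamma,\,s+\Z),\qquad
\widetilde\Phi(y,z)=\Phi(b^{-\{z\}}y)\,\chi(\{z\}),
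\]
and $\widetilde\Phi$ is continuous on the nilmanifold $G/\Gamma\times\R/\Z$. So if $F_i$ is structured, then for a.e.\ $x$ the function $F_i(x,p_i(t))$ is, for large $t$, a uniform limit of nilweights of the form $\Phi_i(b_i^{p_i(t)}\Gamma_i)$.

If all the $F_i$ are structured, convergence and assertion (2) follow from Lemma \ref{weights}(1) and (2).

Now suppose that some $F_j$ is uniform, and choose such a $j$ with $d=\deg p_j$ maximal. The factors of degree greater than $d$ are structured, so for a.e.\ $x$ they can be absorbed into $W$ with an arbitrarily small uniform error. The factors of degree less than $d$ form a function $V$ as in Proposition \ref{vanish}. By \eqref{nil}, that proposition applies to the factors of degree $d$, with $F_j$ in the role of $F_0$. Its null set does not depend on $V$ or $W$, so the limit exists and is $0$. This proves convergence and (1). It also proves (2) in this case, since $\M F_j=0$. \qed

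\subsubsection{Proof of the Main Theorem}
Apply Theorem \ref{general} with $W=1$ and $F_i(x,s)=f_i(T_i^sx)$. Each $T_j^s$ commutes with $T_j$ and so preserves $\ZZ_\infty(T_j)$. This gives (1). The ergodic theorem for flows and \eqref{birkhoff} show that $\M F_i=\E(f_i|\I_i)$, which gives (2). \qed

\subsubsection{Proof of the Corollary}
The functions $a_i(t)=p_i(t^{1/m})$ have bounded derivatives on $[1,\infty)$. Suppose first that $a_i$ is an affine function with rational slope. We then increase its constant term slightly, so that the integers $[a_i(n)]$ do not change and $a_i(n)$ stays at a positive distance from $\Z$. Otherwise either $a_i$ is affine with irrational slope, or $a_i(t)=ct+bt^\gamma+(\text{lower powers})$ with $b\ne0$ and $0<\gamma<1$. In both cases $a_i(n)$ is equidistributed modulo $1$, by the classical criteria of Weyl and Fej\'er and partial summation. So for small $\eta>0$, the set of $n$ for which some $[a_i(t)]$ is non-constant on $[n,n+\eta]$ has upper density $O(\eta)$.

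Let $w_\eta\ge0$ be continuous and $1$-periodic, with mean $1$ and support in $[0,\eta]+\Z$. Then
\begin{equation}\label{sample}
\frac1N\sum_{n=1}^N\prod_if_i\big(T_i^{[a_i(n)]}x\big)
=\E_{t\in[0,N]}\,w_\eta(t)\prod_if_i\big(T_i^{[a_i(t)]}x\big)+O(\eta)+o(1).
\end{equation}
The average on the right is $\E_{t\in[0,N]}\,g(t^{1/m})$, where
\[
g(v)=w_\eta(v^m)\prod_if_i\big(T_i^{[p_i(v)]}x\big).
\]
The function $w_\eta(v^m)$ is a nilweight. By Theorem \ref{general}, $\E_{v\in[0,R]}\,g(v)$ converges for a.e.\ $x$ and all $\eta$, and the limit is $0$ if $\E(f_j|\ZZ_\infty(T_j))=0$ for some $j$. Integration by parts shows that $\E_{t\in[0,N]}\,g(t^{1/m})$ has the same limit. Let $\eta\to0$ in \eqref{sample}. \qed

\end{document}
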